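\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{propalph}[thmalph]{Proposition}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\stir}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title[Tangent lines and linear subspaces of hypersurfaces]{Tangent lines of high order and linear subspaces of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every smooth complex hypersurface of degree $d$ in $\PP^n$ and every $\kappa\le n$, the lines meeting it in at most $d-\kappa$ points form a family of the expected codimension $\kappa$. Hence the pointed lines with contact of order at least $r$ have the expected dimension for all $r\le\min(d,n)+1$; \textsc{Beheshti} and \textsc{Mukhopadhyay} recently obtained the case $r=6$. We also study the homogeneous degeneration of a hypersurface of $\PP^{2m+1}$ along an $m$-plane. We deduce that the largest number of $m$-planes on a smooth hypersurface of degree $d$ in $\PP^{2m+1}$ grows like $d^{m+1}$, as for the \textsc{Fermat} hypersurface. This determines the order of growth in a problem of \textsc{Starr} for all $m$; it was known for $m\le2$. Two conjectures close the paper.
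\end{abstract}

\maketitle

\section{Introduction and statement of the results}

We work over $\C$; for background on lines and contact loci see \cite[Chapters~6 and~11]{EH16}. Let $\PP^n$ be the space of lines in a vector space $V$ of dimension $n+1$. We write $\GG$ for the Grassmannian of lines in $\PP^n$, and $I$ for the variety of pointed lines $(p,\ell)$, $p\in\ell$. They have dimensions $2n-2$ and $2n-1$. An \textsl{$m$-plane} is a linear subspace of dimension $m$. To a hypersurface $X=\{f=0\}$ of degree $d$ we attach:
\begin{itemize}
\item the variety $F(X)\subset\GG$ of lines contained in $X$;
\item the closed subset $\TT_\kappa(X)\subset\GG\setminus F(X)$ of lines meeting $X$ in at most $d-\kappa$ distinct points, whose expected dimension is $2n-2-\kappa$;
\item the scheme $Z_r(X)\subset I$ of pairs $(p,\ell)$ such that $f|_\ell$ vanishes to order at least $r$ at $p$, whose expected dimension is $2n-1-r$.
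\end{itemize}

A smooth hypersurface of degree $d\ge3$ in $\PP^{2m+1}$ contains finitely many $m$-planes, by a theorem of \textsc{Starr} \cite[Appendix]{BHB06}. Let $\nu_m(d)$ be their largest possible number. The basic example is the \textsc{Fermat} hypersurface
\[
x_0^d+x_1^d+\cdots+x_{2m+1}^d=0 .
\]
Splitting the variables into pairs, and imposing on each pair a relation $x_i=\varepsilon x_j$ with $\varepsilon^d=-1$, gives $(2m+1)!!\,d^{m+1}$ distinct $m$-planes on it. \textsc{Starr} \cite{Sta} considered the problem of bounding $\nu_m(d)$, and suggested using lines of high contact. This leads to two questions. Is $d^{m+1}$ the true order of growth of $\nu_m(d)$? Does $Z_r(X)$ have the expected dimension for \emph{every} smooth $X$?

For surfaces, the classical study of $Z_4(X)$ by \textsc{Salmon} and \textsc{Clebsch} gives $\nu_1(d)\le11d^2-24d$; see \textsc{Bauer} and \textsc{Rams} \cite{BR19} for its history and a sharper bound. \textsc{Beheshti} and \textsc{Mukhopadhyay} \cite{BMu26} proved that $Z_6(X)$ has the expected dimension when $d\ge n\ge5$, and deduced that $\nu_2(d)\le225d^3-1370d^2+1800d$ for $d\ge6$. The case $r=d+1\le n+1$ is the conjecture of \textsc{de Jong} and \textsc{Debarre}, proved by \textsc{Yu} \cite{Yu26}. As far as we know, the first question was open for $m\ge3$ and the second for $7\le r\le d$. We answer both, the second in the optimal range of $r$.

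Proposition~\ref{prop:degeneration} below adapts part of the method by which \textsc{Bedrouni} and \textsc{Mar\'{\i}n} \cite{BMa20,BMa19} study plane foliations with many invariant lines. They degenerate the foliation along each line to a homogeneous model, encode that model by a self-map of the line, and compare local indices with their sum along the line. For foliations, invariant lines are counted by the inflection divisor \cite{Per01}, whose kinship with \textsc{Salmon}'s curve is explained in \cite{FP15}. We carry the degeneration and its self-map over to hypersurfaces.

Let $X=\{f=0\}\subset\PP^{2m+1}$ have degree $d$, and let $\Lambda$ be an $m$-plane in its smooth locus, that is, $\Lambda\subset X$ and $\dd f$ has no zero on $\Lambda$. Choose coordinates $x=(x_0,\dots,x_m)$ and $y=(y_0,\dots,y_m)$ with $\Lambda=\{y=0\}$. Then
\[
\lim_{\varepsilon\to0}\varepsilon^{-1}f(x,\varepsilon y)=y_0\,g_0(x)+\cdots+y_m\,g_m(x),
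\]
where the $g_i$ are forms of degree $d-1$ without common zero on $\Lambda$. We call the hypersurface $X_\Lambda=\{\sum y_ig_i=0\}$ the \textsl{homogeneous degeneration of $X$ along $\Lambda$}. It is encoded by the finite morphism
\[
\mathcal G_\Lambda=[g_0:\dots:g_m]\colon\Lambda\longrightarrow\PP^m,
\]
which is the restriction to $\Lambda$ of the \textsc{Gauss} map of $X$. For a linear subspace $\Pi$, let $I_\Pi\subset I$ be the variety of pointed lines in $\Pi$. For a line $\ell$, let $\Gamma_\ell\subset I$ be the curve $\{(p,\ell):p\in\ell\}$.

\begin{propalph}\label{prop:degeneration}
Let $\Lambda$ be an $m$-plane in the smooth locus of a hypersurface $X\subset\PP^{2m+1}$ of degree $d\ge3$.
\begin{itemize}
\item[(a)] $\Lambda$ is an isolated point of the variety of $m$-planes of $X$.
\item[(b)] Assume $d\ge\frac{m(m+1)}2+2$. If $\ell$ is a general line of $\Lambda$ and $\Pi$ is an $(m+2)$-plane with $\Pi\cap\Lambda=\ell$, then $\Gamma_\ell$ is an irreducible component of $Z_{2m+2}(X)\cap I_\Pi$, of multiplicity one.
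\end{itemize}
\end{propalph}

Part~(a) is \textsc{Starr}'s observation. Part~(b) is already enough for the first question. The second is answered by the next theorem, which treats all types of tangency at once.

\begin{thmalph}\label{thm:tangent}
Let $X\subset\PP^n$, $n\ge2$, be a smooth hypersurface of degree $d\ge2$.
\begin{itemize}
\item[(a)] For $0\le\kappa\le n$, every irreducible component of $\TT_\kappa(X)$ has dimension $2n-2-\kappa$. In particular $\dim\TT_\kappa(X)\le n-2$ for all $\kappa\ge n$.
\item[(b)] \textup{(\textsc{Yu} \cite{Yu26})} $\dim F(X)\le2n-3-\min(d,n)$.
\end{itemize}
\end{thmalph}

The proof plays an upper bound against a lower bound for the degree of the limiting tangent spaces along a general line of a family. This strategy is \textsc{Yu}'s, and we claim no novelty for it or for~(b), which we reprove in a few lines. The new point in~(a) is that the lines do not lie in $X$. An inequality between local indices shows that the variety they sweep out is nevertheless tangent to $X$, in the limit, at one point of each line. We then obtain the lower bound on the locus of these points.

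\begin{coralph}\label{cor:contact}
Let $X$ be as in Theorem~\ref{thm:tangent} and let $1\le r\le\min(d,n)+1$. Then every irreducible component of $Z_r(X)$ has dimension $2n-1-r$.
\end{coralph}

\begin{rem}
The ranges of $\kappa$ and $r$ are optimal. For $r>d+1$ we have $Z_r(X)=Z_{d+1}(X)$. If $X$ is the \textsc{Fermat} hypersurface of $\PP^n$ and $p=[1:\varepsilon:0:\dots:0]$ with $\varepsilon^d=-1$, the tangent hyperplane at $p$ cuts out a cone with vertex $p$. The lines through $p$ in this hyperplane form a family of dimension $n-2$, and the general one meets $X$ only at $p$. This exceeds the expected dimension of $\TT_\kappa(X)$ for $n<\kappa<d$, and that of $Z_r(X)$ for $r>n+1$.
\end{rem}

Define the \textsc{Stirling} numbers by $t(t+1)\cdots(t+k-1)=\sum_a\stir{k}{a}t^a$, and put
\[
P_m(d)=\sum_{a=1}^{m+1}(-1)^{m+1-a}\binom{2m+3-a}{m+1-a}\stir{2m+2}{a}\,d^{\,a}.
\]
This polynomial has degree $m+1$. Proposition~\ref{prop:degeneration} and Corollary~\ref{cor:contact} lead to the following count.

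\begin{thmalph}\label{thm:planes}
Let $X\subset\PP^{2m+1}$, $m\ge1$, be a hypersurface of degree $d\ge3$. The number of $m$-planes in the smooth locus of $X$ is at most $d^{(m+1)^2}$. It is at most $P_m(d)$ in each of the following cases:
\begin{itemize}
\item[(1)] $d\ge\frac{m(m+1)}2+2$, the singularities of $X$ being arbitrary;
\item[(2)] $d\ge2m+1$ and $X$ is smooth.
\end{itemize}
\end{thmalph}

For $m=1$ this is the classical bound, and it does not improve on \cite{BR19}. For $m=2$ the polynomial is that of \cite{BMu26}, and the bound now covers quintics and singular fourfolds as well.

\begin{coralph}\label{cor:growth}
For every $m\ge1$ there is a constant $C_m$ such that, for all $d\ge3$,
\[
(2m+1)!!\;d^{m+1}\le\nu_m(d)\le C_m\,d^{m+1}.
\]
\end{coralph}

We do not determine the exact value of $\nu_m(d)$; see \S\ref{sec:conj}.

\section{Proofs of the main results}

\begin{proof}[Proof of Proposition~\ref{prop:degeneration}]
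(a) The $m$-planes close to $\Lambda$ are the graphs $y=u(x)$ of linear maps $u=(u_0,\dots,u_m)$. Such a graph lies in $X$ when $f(x,u(x))\equiv0$. The part of this equation which is linear in $u$ is $\sum u_ig_i\equiv0$, the condition for the graph to lie in $X_\Lambda$. The $g_i$ form a regular sequence, so their relations are generated by the \textsc{Koszul} relations, whose coefficients have degree $d-1\ge2$. The linearized equation therefore forces $u=0$, and $\Lambda$ is isolated.

(b) We first show that the only line of $X_\Lambda$ which is a graph over $\ell$ is $\ell$ itself. These graphs are the sections of $K(1)|_\ell$, where
\[
K=\ker\big(\OO_\Lambda^{\,m+1}\xrightarrow{\ (g_i)\ }\OO_\Lambda(d-1)\big)=\mathcal G_\Lambda^*\big(\Omega^1_{\PP^m}(1)\big).
\]
The bundle $K$ has rank $m$ and degree $1-d$. It is slope semistable, because $\Omega^1_{\PP^m}$ is, and pull-back by a finite surjective morphism preserves semistability in characteristic zero \cite[Lemma~3.2.2]{HL10}. Write $K|_\ell=\bigoplus\OO(a_i)$ with $a_1\ge\dots\ge a_m$. The theorem of \textsc{Grauert}, \textsc{M\"ulich} and \textsc{Spindler} \cite[Chapter~II, \S2.1]{OSS80} says that $a_i-a_{i+1}\le1$ for a semistable bundle and a general line. If $a_1\ge-1$, then $a_i\ge-i$ for all $i$, so $d-1\le m(m+1)/2$, contrary to the hypothesis. Hence $H^0(K(1)|_\ell)=0$.

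Now choose the coordinates so that $\Pi=\{x_2=\dots=x_m=0\}$. The lines of $\Pi$ close to $\ell$ are the graphs $y=u(x_0,x_1)$, where $u$ ranges over a vector space of dimension $2m+2$. The restriction of $f$ to such a graph is $\sum u_ig_i|_\ell$, up to terms of order at least two in $u$. We have just seen that $u\mapsto\sum u_ig_i|_\ell$ is injective. Its image is thus a space of binary forms of dimension $2m+2$, with nonzero Wronskian.

At a point $p\in\ell$ where the Wronskian does not vanish, no nonzero form of this space vanishes to order $2m+2$. So the $2m+2$ equations of $Z_{2m+2}(X)\cap I_\Pi$ have independent differentials at $(p,\ell)$. As $\dim I_\Pi=2m+3$, this scheme is a smooth curve near $(p,\ell)$, and it contains $\Gamma_\ell$.
\end{proof}

Four lemmas prepare the proof of Theorem~\ref{thm:tangent}. The first is a variant of \textsc{de Rham}'s division lemma \cite{dR54}.

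\begin{lem}\label{lem:division}
Let $S$ be a smooth irreducible projective variety, and $H$ a globally generated line bundle on $S$ with $H^{\dim S}>0$. Let $\delta\ge1$, $b$ and $c$ be integers with $1\le c\le\dim S$. Let
\[
\theta\in H^0(S,H^{\otimes\delta})\otimes V^*,\qquad\omega\in H^0(S,H^{\otimes b})\otimes\textstyle\bigwedge^cV^*.
\]
If $\theta$ vanishes nowhere, $\omega\ne0$ and $\theta\wedge\omega=0$, then $b\ge\delta$.
\end{lem}

\begin{proof}
We use induction on $c$. If $c=1$, then $\omega=g\,\theta$ for a nonzero section $g$ of $H^{\otimes(b-\delta)}$. Intersecting its divisor with $H^{\dim S-1}$ gives $b\ge\delta$.

Let $c\ge2$. The sections $\theta(v)$, $v\in V$, form a linear system without base point. The image of the associated morphism has dimension $\dim S\ge2$, since $H^{\dim S}>0$. By the theorems of \textsc{Bertini}, the divisor $D_v=\{\theta(v)=0\}$ is smooth and irreducible for general $v$. Moreover $H^{\dim S-1}\cdot D_v=\delta H^{\dim S}>0$. Contracting the identity $\theta\wedge\omega=0$ with $v$ shows that $\theta\wedge\iota_v\omega=0$ on $D_v$.

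It remains to see that $\iota_v\omega$ is not identically zero on $D_v$. The variety $J=\{(s,v):\theta_s(v)=0\}$ is a vector bundle over $S$, hence irreducible, and it dominates $V$. If $\omega_s\ne0$, then $\iota_v\omega_s$ cannot vanish for all $v$ in the hyperplane $\ker\theta_s$, because $c\ge2$. So the condition $\iota_v\omega_s=0$ defines a proper closed subset of $J$, which does not contain the general fibre $D_v$ of $J\to V$. The induction hypothesis now applies to $D_v$, $\theta|_{D_v}$ and $\iota_v\omega|_{D_v}$.
\end{proof}

By a \textsl{family of lines} we mean an irreducible projective variety $W$ with a morphism $W\to\GG$, $z\mapsto\ell_z$, which is generically finite onto its image. Let $U\to W$ be the universal line and $\ev\colon U\to\PP^n$ the evaluation map. Put
\[
Y=\ev(U),\qquad w=\dim W,\qquad c=n-\dim Y.
\]
By generic smoothness there is a dense open subset $W^\circ\subset W$ with the following properties for each $z\in W^\circ$:
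\begin{itemize}
\item $W$ is smooth at $z$, and the differential of $W\to\GG$ at $z$ is injective;
\item for general $x\in\ell_z$, the variety $Y$ is smooth at $x$ and $\ev$ has rank $n-c$ at $(z,x)$.
\end{itemize}
We are free to shrink $W^\circ$.

Fix $z\in W^\circ$ and write $\ell=\ell_z=\PP(L)$. The normal bundle of $\ell$ is $\mathcal N=(V/L)\otimes\OO_\ell(1)$, and the tangent space $T_zW$ is a subspace of $H^0(\ell,\mathcal N)$. Let $M_0\subset\mathcal N$ be the subsheaf generated by $T_zW$, and let $M\subset\mathcal N$ be its saturation. Both have rank $n-c-1$. For $x\in\ell$ we define:
\begin{itemize}
\item the \textsl{index} $\lambda_x$, which is the length of $M/M_0$ at $x$;
\item the subspace $E_x\subset V$, of codimension $c$, which contains $L$ and is such that $E_x/L$ is the fibre of the subbundle $M(-1)\subset(V/L)\otimes\OO_\ell$ at $x$.
\end{itemize}
For general $x\in\ell$, the projective space $\PP(E_x)$ is the tangent space of $Y$ at $x$. At the other points it is the limit of these tangent spaces along $\ell$. The morphism $\ell\to\PP(\bigwedge^cV^*)$, $x\mapsto\bigwedge^cE_x^\perp$, has degree
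\[
b(z)=-\deg M(-1)\ge0.
\]
The next inequality extends the classical count of focal points on a line of a congruence. It loosely resembles the \textsc{Camacho}--\textsc{Sad} formula used in \cite{BMa19}.

\begin{lem}\label{lem:index}
For $z\in W^\circ$ we have $b(z)+\sum_{x\in\ell_z}\lambda_x\le2(n-c-1)-w$.
\end{lem}

\begin{proof}
The sheaf $M_0$ is a globally generated vector bundle on $\PP^1$, so
\[
w\le h^0(M_0)=\deg M_0+n-c-1 .
\]
On the other hand $b(z)=n-c-1-\deg M$ and $\sum\lambda_x=\deg M-\deg M_0$. Their sum is $n-c-1-\deg M_0$.
\end{proof}

\begin{lem}\label{lem:tangency}
Let $z\in W^\circ$. Suppose that for $z'$ near $z$ there is a point $p(z')\in\ell_{z'}$, depending holomorphically on $z'$, at which $f|_{\ell_{z'}}$ vanishes to order at least $k$. Put $p=p(z)$. If $\lambda_p<k-1$, then $\dd f_p$ vanishes on $E_p$.
\end{lem}

\begin{proof}
Choose holomorphic vectors $A(z'),B(z')\in V$ spanning $\ell_{z'}$, with $[A(z')]=p(z')$. Then
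\[
f\big(A(z')+tB(z')\big)=t^k\,\varphi(z',t)
\]
with $\varphi$ holomorphic. Let $\theta(t)\in V^*$ be the differential of $f$ at $A(z)+tB(z)$. Differentiating in $t$, applying \textsc{Euler}'s identity, and differentiating along $\partial\in T_zW$, we get respectively
\[
\theta(t)(B)=O(t^{k-1}),\qquad\theta(t)(A+tB)=O(t^k),\qquad\theta(t)(\partial A+t\,\partial B)=O(t^k).
\]
Near $t=0$, the vectors $A$, $B$ and $\partial A+t\,\partial B$ generate the inverse image of $M_0(-1)$ in $V\otimes\OO_\ell$. So $\theta(t)$ maps this inverse image into $t^{k-1}\OO$.

Any $v\in E_p$ extends to a local section $v(t)$ of the inverse image of $M(-1)$. By definition of the index, $t^{\lambda_p}v(t)$ lies in the inverse image of $M_0(-1)$. Therefore $\theta(t)(v(t))=O(t^{k-1-\lambda_p})$, and $\theta(0)(v)=0$.
\end{proof}

The last lemma concerns the cone formed by the lines of the family through a general point.

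\begin{lem}\label{lem:cone}
Assume $c\ge1$ and let $o$ be a general point of $Y$. There are a smooth irreducible projective variety $S$ of dimension $w+1-n+c$ and a morphism $S\to W$, birational onto its image, whose image meets $W^\circ$ and parametrizes lines through $o$.

Let $C\to S$ be the pull-back of $U$, and let $H$ be the pull-back of $\OO_{\PP^n}(1)$ to $C$. Then $H^{\dim C}>0$. Moreover there are an integer $b$ and an element
\[
\omega\in H^0(C,H^{\otimes b})\otimes\textstyle\bigwedge^cV^*
\]
such that, for general $s\in S$, we have $b=b(s)$ and $\omega(x)$ spans $\bigwedge^cE_x^\perp$ at every point $x$ of the fibre $C_s=\ell_s$.
\end{lem}

\begin{proof}
The restriction of $\ev$ to $U|_{W^\circ}$ dominates $Y$. So its fibre over $o$ has an irreducible component of dimension $w+1-(n-c)$, and this component embeds in $W^\circ$. Let $S$ be a resolution of its closure in $W$. The map $S\to\GG$ is generically finite onto its image, and two distinct lines through $o$ meet only at $o$. Hence $C\to\PP^n$ is generically finite onto its image, that is, $H^{\dim C}>0$.

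Let $C_0\subset C$ be the section given by $o$. Compose $C\to Y$ with the \textsc{Gauss} map of $Y$ and the \textsc{Pl\"ucker} embedding. This gives a rational map $\gamma\colon C\dashrightarrow\PP(\bigwedge^cV^*)$. As $o$ is a smooth point of $Y$, the map $\gamma$ is regular near $C_0$ and constant on $C_0$.

Since $C$ is smooth, $\gamma$ is defined by some $\omega\in H^0(C,\mathcal L)\otimes\bigwedge^cV^*$, where $\mathcal L$ is a line bundle and the zero set of $\omega$ is the indeterminacy locus of $\gamma$. That set misses $C_0$, so $\mathcal L|_{C_0}$ is trivial. It has codimension at least two, so it misses the general fibre $C_s$. On such a fibre $\gamma$ agrees with $x\mapsto\bigwedge^cE_x^\perp$ at a general point, hence everywhere. Thus $\mathcal L$ has degree $b=b(s)$ on the fibres.

It follows that $\mathcal L\otimes H^{\otimes(-b)}$ is pulled back from $S$. It is trivial on the section $C_0$, and so it is trivial.
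\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
(a) We may assume $1\le\kappa\le d-1$, since $\TT_0(X)$ is open in $\GG$ and $\TT_\kappa(X)$ is empty for $\kappa\ge d$. Locally on $\GG\setminus F(X)$, the restriction $f|_\ell$ defines a morphism to the projective space of binary forms of degree $d$. The forms with at most $d-\kappa$ distinct roots are a closed subset of pure codimension $\kappa$. Hence every component of $\TT_\kappa(X)$ has dimension at least $2n-2-\kappa$.

Suppose that some component $\Sigma$ has dimension $w\ge2n-1-\kappa$. A general line of $\Sigma$ cuts on $X$ a divisor $k_1p_1+\dots+k_jp_j$, with distinct points $p_i$ and fixed multiplicities $k_i$, and
\[
\textstyle\sum_i(k_i-1)=d-j\ge\kappa .
\]
Among the components of the variety of these tuples $(\ell,p_1,\dots,p_j)$, choose one which dominates $\Sigma$. Let $W$ be its closure in $\GG\times X^j$. This is a family of lines of dimension $w$, equipped with morphisms $p_i\colon W\to X$ such that $p_i(z)\in\ell_z$. Shrink $W^\circ$ so that its points are tuples as above.

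For every $z\in W^\circ$, Lemma~\ref{lem:index} gives
\begin{equation}\label{eq:upper}
b(z)+\sum_{x\in\ell_z}\lambda_x\le\kappa-1-2c .
\end{equation}
In particular $\sum_i\lambda_{p_i}<\sum_i(k_i-1)$. So $\lambda_{p_i}<k_i-1$ for at least one $i$, and by Lemma~\ref{lem:tangency},
\begin{equation}\label{eq:tangent}
\dd f_{p_i}\ \text{vanishes on}\ E_{p_i}\quad\text{for at least one }i.
\end{equation}
As $X$ is smooth, $\dd f_{p_i}\ne0$. Therefore $c\ge1$.

Let $o$, $S$, $C$, $b$ and $\omega$ be as in Lemma~\ref{lem:cone}. Since $\kappa\le n$,
\[
\dim S=w+1-n+c\ge n-\kappa+c\ge c .
\]
Each $p_i$ defines a section of $C\to S$. Pulling back $\omega$ by this section, and $\dd f$ by $p_i$, we obtain
\[
\omega_i\in H^0(S,H_i^{\otimes b})\otimes\textstyle\bigwedge^cV^*,\qquad\theta_i\in H^0(S,H_i^{\otimes(d-1)})\otimes V^*,
\]
where $H_i=p_i^*\OO(1)$. We have $\omega_i\ne0$, because $\omega$ has no zero on a general fibre. The section $\theta_i$ vanishes nowhere, because $X$ is smooth. By \eqref{eq:tangent}, at a general point of $S$ at least one of the products $\theta_i\wedge\omega_i$ vanishes. As $S$ is irreducible, there is an $i$ for which $\theta_i\wedge\omega_i=0$ identically.

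The general line of $W$ is not contained in $X$, so the general point $o\in Y$ is not on $X$. Thus $\ell_s$ is the line joining $o$ to $p_i(s)$. It follows that $p_i\colon S\to X$ is generically finite onto its image, that is, $H_i^{\dim S}>0$. Lemma~\ref{lem:division} now gives $b\ge d-1\ge\kappa$, which contradicts~\eqref{eq:upper}.

The last assertion of (a) follows from the inclusion $\TT_\kappa(X)\subset\TT_n(X)$ for $\kappa\ge n$.

(b) Suppose that $W$ is a component of $F(X)$ of dimension $w\ge2n-2-\min(d,n)$. Then $Y\subset X$, so $c\ge1$. Take $C$, $b$ and $\omega$ as in Lemma~\ref{lem:cone}. Lemma~\ref{lem:index} gives $b\le\min(d,n)-2c\le d-2$, while $\dim C=w+2-n+c\ge c$. The pull-back $\theta$ of $\dd f$ to $C$ vanishes nowhere. It satisfies $\theta\wedge\omega=0$, because the tangent spaces of $Y$ lie in those of $X$. Lemma~\ref{lem:division}, applied on $C$, gives $b\ge d-1$, a contradiction.
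\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contact}]
Let $Z$ be a component of $Z_r(X)$. Locally $Z_r(X)$ is defined by $r$ equations, so $\dim Z\ge2n-1-r$.

If the line of a general point of $Z$ is not contained in $X$, then an open subset of $Z$ maps to $\TT_{r-1}(X)$ with finite fibres. As $r-1\le n$, Theorem~\ref{thm:tangent}(a) gives $\dim Z\le2n-1-r$. Otherwise, Theorem~\ref{thm:tangent}(b) gives
\[
\dim Z\le\dim F(X)+1\le2n-2-\min(d,n)\le2n-1-r .\qedhere
\]
\end{proof}

Theorem~\ref{thm:planes} rests on the following count. Its ingredients are standard; see \cite[Chapter~11]{EH16} and \cite[Chapter~12]{Ful98}.

\begin{lem}\label{lem:count}
Let $\Pi\subset\PP^n$ be an $(m+2)$-plane, and $X\subset\PP^n$ any hypersurface of degree $d\ge2m+1$. There are at most $P_m(d)$ lines $\ell\subset\Pi$ such that $\Gamma_\ell$ is an irreducible component of $Z_{2m+2}(X)\cap I_\Pi$.
\end{lem}

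\begin{proof}
Let $\mathcal E$ be the vector bundle on $I_\Pi$ whose fibre at $(p,\ell)$ is the space of $(2m+1)$-jets at $p$ of sections of $\OO_\ell(d)$. It has rank $2m+2$, and it is generated by the forms of degree $d$ because $d\ge2m+1$. The equation of $X$ gives a section $\sigma$ of $\mathcal E$, whose zero scheme is $Z_{2m+2}(X)\cap I_\Pi$.

Let $\sigma'$ be a general section of $\mathcal E$. For all but finitely many $\varepsilon$, the zero scheme of $\sigma+\varepsilon\sigma'$ is empty or of pure dimension one, and it represents $c_{2m+2}(\mathcal E)$. Its limit as $\varepsilon\to0$ is an effective cycle in the same class.

This limit contains every one-dimensional irreducible component $\Gamma$ of $\{\sigma=0\}$. Indeed, all components of $\{\sigma+\varepsilon\sigma'=0\}\subset I_\Pi\times\C$ have dimension at least two. One which contains $\Gamma\times\{0\}$ cannot lie in $\{\varepsilon=0\}$, so it dominates $\C$.

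Let $h$ be the pull-back to $I_\Pi$ of the hyperplane class of $\Pi$. It is nef and $h\cdot\Gamma_\ell=1$. So the number of lines in question is at most $\int h\cdot c_{2m+2}(\mathcal E)$.

To compute this number, identify $I_\Pi$ with the bundle of tangent directions of $\Pi$, and let $\xi$ be the first \textsc{Chern} class of the line bundle with fibres $T_p^*\ell$. Filtering $\mathcal E$ by the order of vanishing at $p$ gives
\[
c_{2m+2}(\mathcal E)=\prod_{j=0}^{2m+1}(d\,h+j\,\xi)=\sum_a\stir{2m+2}{a}\,d^{\,a}\,h^a\,\xi^{2m+2-a}.
\]
The total \textsc{Segre} class of $T_\Pi$ is $(1+h)^{-m-3}$. Hence
\[
\int h^{m+2-i}\,\xi^{m+1+i}=(-1)^i\binom{m+2+i}{i}\qquad(0\le i\le m+2),
\]
and the integral is zero for $i<0$. Taking $i=m+1-a$, we find $\int h\cdot c_{2m+2}(\mathcal E)=P_m(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
Let $\Lambda_1,\dots,\Lambda_N$ be distinct $m$-planes in the smooth locus of $X$. In general coordinates $(x,y)$ they are all graphs $y=u(x)$. They are then solutions of the system $f(x,u(x))\equiv0$, which consists of equations of degree at most $d$ in $(m+1)^2$ unknowns. These solutions are isolated, by Proposition~\ref{prop:degeneration}(a). \textsc{B\'ezout}'s inequality gives $N\le d^{(m+1)^2}$.

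Now let $\Pi$ be a general $(m+2)$-plane. Each $\ell_i=\Lambda_i\cap\Pi$ is a general line of $\Lambda_i$. These lines are distinct, because for $i\ne j$ the space $\Lambda_i\cap\Lambda_j$ has dimension at most $m-1$ and so meets $\Pi$ in at most one point. The curves $\Gamma_{\ell_i}$ lie in $Z_{2m+2}(X)\cap I_\Pi$. We claim that they are irreducible components of it.

In case~(1) this is Proposition~\ref{prop:degeneration}(b). In case~(2) we have $2m+2=\min(d,2m+1)+1$, so $\dim Z_{2m+2}(X)\le2m-1$ by Corollary~\ref{cor:contact}. The variety $I$ is homogeneous of dimension $4m+1$, and $I_\Pi$ is a general translate of a subvariety of dimension $2m+3$. By \textsc{Kleiman}'s theorem on general translates \cite{Kle74}, $Z_{2m+2}(X)\cap I_\Pi$ has dimension at most one. This proves the claim.

In both cases $d\ge2m+1$, since $\frac{m(m+1)}2+2-(2m+1)=\frac{(m-1)(m-2)}2\ge0$. Lemma~\ref{lem:count} gives $N\le P_m(d)$.
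\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The lower bound comes from the \textsc{Fermat} hypersurface. By Theorem~\ref{thm:planes}, $\nu_m(d)$ is at most $P_m(d)$ for $d\ge2m+1$, and at most $(2m)^{(m+1)^2}$ for $3\le d\le2m$. The polynomial $P_m$ has degree $m+1$.
\end{proof}

Table~\ref{tab} lists the first polynomials. As a check, $P_m(2m+1)$ must be the number of lines on a general hypersurface of degree $2m+1$ in $\PP^{m+2}$. The last column does give these classical numbers.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|l|c|}\hline
$m$ & $(2m+1)!!$ & $P_m(d)$ & $P_m(2m+1)$\\\hline
$1$ & $3$ & $11d^2-24d$ & $27$\\\hline
$2$ & $15$ & $225d^3-1370d^2+1800d$ & $2875$\\\hline
$3$ & $105$ & $6769d^4-78792d^3+274428d^2-282240d$ & $698005$\\\hline
\end{tabular}
\medskip
\caption{The \textsc{Fermat} constants and the upper bounds of Theorem~\ref{thm:planes}.}\label{tab}
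\end{table}

\section{Conjectures}\label{sec:conj}

The leading coefficient of $P_m$ is the elementary symmetric function of degree $m+1$ in $1,\dots,2m+1$. By \textsc{Maclaurin}'s inequality it is at most $4^m(m+1)^{m+1}$, while $(2m+1)!!\ge(m+1)!\ge((m+1)/e)^{m+1}$. So our upper and lower bounds differ, for large $d$, by a factor of at most $(4e)^{m+1}$. We expect the lower one to be exact.

\begin{conj}
For each $m\ge1$ and all sufficiently large $d$, one has $\nu_m(d)=(2m+1)!!\,d^{m+1}$.
\end{conj}

This is open even for $m=1$, where the surfaces known to us with more than $3d^2$ lines have degree $4$, $5$, $6$, $8$, $12$ or $20$ \cite{BS07,YZ26}. The formula holds for cubic fourfolds, by a theorem of \textsc{Degtyarev}, \textsc{Itenberg} and \textsc{Ottem} \cite{DIO23}.

\begin{rem}
Some degrees must be excluded for $m=2$ as well. Let $\phi(s,t)=st(s^{10}+11s^5t^5-t^{10})$. The surface $\phi(x_0,x_1)+\phi(x_2,x_3)=0$ contains $720$ lines disjoint from the two axes $\{x_0=x_1=0\}$ and $\{x_2=x_3=0\}$, by \cite[\S3]{BS07}. Consider the smooth fourfold
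\[
\phi(x_0,x_1)+\phi(x_2,x_3)+\phi(x_4,x_5)=0 .
\]
Joining such a line, for two of the summands, to a root of the third gives $3\cdot720\cdot12$ planes. Joining one root of each summand gives $12^3$ more. Hence $\nu_2(12)\ge16\cdot12^3>15\cdot12^3$.
\end{rem}

The quadratic condition on $d$ in Proposition~\ref{prop:degeneration}(b) was used only to exclude linear relations among the $g_i$ on a general line. Counting dimensions shows that such relations always exist when $d\le2m$. We believe that there is no other obstruction.

\begin{conj}
Let $g_0,\dots,g_m$ be forms of degree $\delta\ge2m$ on $\PP^m$ without common zero. Then their restrictions to a general line satisfy no nontrivial relation with linear coefficients.
\end{conj}

The proof of Proposition~\ref{prop:degeneration} establishes this when $\delta>m(m+1)/2$, and so completely for $m\le2$. The conjecture would give the bound $P_m(d)$ for singular hypersurfaces in the whole range $d\ge2m+1$.

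\end{document}
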